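\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Dil}{Dil}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[The exact dissipation threshold for blowup]{The Exact Dissipation Threshold for Blowup in Discrete and Averaged Models of the Navier-Stokes Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear combinations of the Katz-Pavlovi\'c and Obukhov models, with nonlinearity of strength $\la^j$ and dissipation rate $\nu_j$ on the $j$-th mode. For every large $\la$ we find a combination with a stable self-similar cascade that carries all of its energy to infinite frequency in finite time. The unforced viscous model then blows up for an open set of data whenever $\sum\la^{-j}\nu_j<\infty$. For regular sequences $\nu_j$ this condition is also necessary. We deduce that the integral condition for global regularity of the slightly supercritical Navier-Stokes equation, conjectured by Tao and proved by Barbato, Morandin and Romito, is necessary and sufficient for an averaged Navier-Stokes equation in $\R^3$. For every $\la>1$ we also determine, up to one borderline case, the inviscid combinations for which all non-zero solutions blow up.
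\end{abstract}

\maketitle

\section{Introduction}\label{intro}

How much dissipation is needed to keep an energy conserving nonlinearity of Euler type from forming a singularity? Consider the three dimensional Navier-Stokes equation with $-\Delta$ replaced by a Fourier multiplier $m(|D|)$. The energy is critical when $m(s)=s^{5/2}$, and in this case global regularity is classical. Tao \cite{T1} showed that it persists for slightly weaker dissipation. By considering a hypothetical cascade that moves all the energy from each scale to the next, he conjectured that regularity holds as long as
\begin{equation}\label{tao}
\int_1^\infty \frac{m(s)}{s^{5/2}}\,\frac{ds}{s}=\infty .
\end{equation}
Barbato, Morandin and Romito proved this under natural monotonicity assumptions, first for a dyadic model \cite{BMR2} and then for the periodic Navier-Stokes equation \cite{BMR3}. In this paper we show that a cascade without any loss does exist, already in the simplest family of discrete models. As a result, the threshold \eqref{tao} is exact for such a model and for an averaged Navier-Stokes equation.

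The family in question is
\begin{equation}\label{model}
u_j'=-\nu_ju_j+N_j(u),\qquad j\ge0,\qquad u_{-1}\equiv0,
\end{equation}
where $\nu_j\ge0$, $\la>1$, and
\begin{equation}\label{N}
N_j(u)=\alpha\big(\la^ju_{j-1}^2-\la^{j+1}u_ju_{j+1}\big)+\beta\big(\la^ju_{j-1}u_j-\la^{j+1}u_{j+1}^2\big).
\end{equation}
The case $\beta=0$ is the Katz-Pavlovi\'c (KP) model \cite{KP}, also known as the Desnyansky-Novikov model, and $\alpha=0$ is the Obukhov model \cite{Ob}. Kiselev and Zlato\v s \cite{KZ} observed that \eqref{N} is the general quadratic nearest neighbor nonlinearity that conserves energy and has the right scaling. We write
\[
\|u\|_{H^s}^2=\sum_{j\ge0}\la^{2sj}u_j^2,\qquad E_j(t)=\sum_{l\ge j}u_l(t)^2,
\]
and by blowup we mean that the $H^1$ solution has a finite lifespan. For $\nu_j=\nu\la^{2\gamma j}$ the energy is critical at $\gamma=1/2$, while the Laplacian in three dimensions corresponds to $\gamma=2/5$.

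It was proved in \cite{KZ} that without viscosity all non-zero solutions of the KP model blow up, whereas solutions of the Obukhov model with data in $H^s$, $s>1$, are global. That paper asked what happens when both $\alpha$ and $\beta$ are non-zero, pointing out that no sign is preserved if $\alpha\beta>0$. Jeong and Li \cite{JL} proved blowup for small $\beta/\alpha>0$. With viscosity, the KP model blows up for $\gamma<1/3$ \cite{C}. Its cascade spreads energy over many modes, and this gives regularity of positive solutions in the three dimensional case \cite{BMR1}; see \cite{Z} for the range $\gamma\ge1/3$ at large $\la$, and \cite{CDF} for a survey.

Three earlier constructions overcome three dimensional viscosity in discrete models. Tao \cite{T2} designed a system with four modes per scale, in which each transfer of energy is delayed and then abrupt, and realized it as an averaged Navier-Stokes equation. His estimates allow a small fixed fraction of the energy to be lost at each step. They cover $m(s)=s^q$ for each $q<5/2$ (see also \cite{Co}), but not logarithmically supercritical dissipation. Palasek \cite{P} obtained blowup for every supercritical power in an Obukhov model with super-exponentially growing frequencies and a smooth force. Closest to our work, Cheskidov, Dai and Palasek \cite{CDP} announced an asymptotically self-similar blowup for \eqref{model} with $\alpha/\beta=10^{-5}$, $\nu_j=4^j$ and $\la$ near $2^{5/2}$, with the proof to appear separately. Their cascade loses a definite fraction of its energy at each step. As they explain, the small KP term seeds each new mode and the Obukhov term amplifies it. The same mechanism operates here.

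Our main result is the following.

\begin{theorem}\label{thm1}
There is $\la_0$ such that for every $\la\ge\la_0$ one can find $\eps_*>0$, with $\log(1/\eps_*)=\frac\pi2\la+O(\log\la)$, for which the model \eqref{model} with $\alpha=\eps_*$, $\beta=1$ has the following properties.

{\rm (a)} Assume that
\begin{equation}\label{sum}
\sum_{j\ge0}\la^{-j}\nu_j<\infty .
\end{equation}
Then for every $\delta\in(0,1)$ there is a non-empty open set of data in $H^3$ whose solutions blow up at a finite time $T$ and satisfy
\begin{equation}\label{loss}
\lim_{t\to T}E_j(t)\ge(1-\delta)E_0(0)\qquad\text{for every } j.
\end{equation}
In particular, $\|u(t)\|_{H^s}\to\infty$ as $t\to T$ for every $s>0$.

{\rm (b)} Assume that the series \eqref{sum} diverges, its terms are non-increasing, and $\inf_j\nu_j>0$. Then every solution with datum in $H^1$ is global.
\end{theorem}

The number $\eps_*$ does not depend on the dissipation. Thus a single nonlinearity produces blowup for all $\gamma<1/2$, and for $\nu_j=\la^j(1+j)^{-q}$, $q\ge0$, it does so exactly when $q>1$. No force is used, and the open set in (a) contains finitely supported data. By \eqref{loss}, nearly all of the initial energy reaches infinite frequency at the instant $T$. Part (b) holds for all $\la,\alpha,\beta$ and is a version of the results of \cite{BMR2,BMR3}. The new part is (a), which rests on the next theorem.

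\begin{theorem}\label{thm2}
Let $\la,\alpha,\beta$ be as in Theorem \ref{thm1}. There is a function $Q$ on $(-\infty,0)$, with $Q(0-)=0$, such that $u_j(t)=Q(\la^jt)$ solves $u_j'=N_j(u)$ for all $j\in\Z$, $t<0$, and has finite, non-zero, constant energy. For each solution constructed in Theorem \ref{thm1}(a) there are $A>0$ and times $t_n\uparrow T$ such that $u_{n+k}(t_n)\to AQ(-\la^k)$ for every $k\in\Z$.
\end{theorem}

This wave leaves nothing behind, since every mode vanishes at the blowup time. Complete loss of energy was found in \cite{CDP} for certain solutions of the inviscid Obukhov model, but their data are only known to lie in $H^s$ for $s<1$, and by \cite{KZ} cannot be smooth.

If the dissipation is supercritical by a power, the coefficients need not be tuned.

\begin{theorem}\label{thm3}
Let $\la\ge\la_0$, $\beta=1$, and $e^{-2\pi\la/3}\le\alpha\le e^{-\pi\la/3}$. If $\sup_j(2/\la)^j\nu_j<\infty$, then \eqref{model} blows up for a non-empty open set of data in $H^3$. This applies to $\nu_j=\nu\la^{2\gamma j}$ with any $\gamma<1/2$ once $\la^{1-2\gamma}\ge2$.
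\end{theorem}

We next return to $\R^3$. The averaged Euler operators of \cite{T2} are obtained by averaging the Euler nonlinearity over rotations, dilations and Fourier multipliers of order zero (see Section \ref{averaged}). They inherit its estimates in the spaces $W^{s,p}$, $1<p<\infty$.

\begin{theorem}\label{thm4}
There is a symmetric averaged Euler bilinear operator $\tilde B$ on $\R^3$, satisfying $\langle\tilde B(u,u),u\rangle=0$, with the following property. Let $m$ be positive and non-decreasing on $(0,\infty)$, with $s^{-5/2}m(s)$ non-increasing. Then
\begin{equation}\label{ANS}
\partial_tu+m(|D|)u=\tilde B(u,u)
\end{equation}
has a global mild solution for every divergence free datum in $H^{10}(\R^3)$ if and only if \eqref{tao} holds. If \eqref{tao} fails, then some solution with a Schwartz datum blows up in finite time in every $H^s(\R^3)$, $s>0$.
\end{theorem}

Consequently, no argument that uses only the energy identity and estimates stable under such averaging can weaken \eqref{tao}. The theorem makes no claim about the true Navier-Stokes nonlinearity.

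Our last result concerns the question of \cite{KZ} for arbitrary $\la$.

\begin{theorem}\label{thm5}
Let $\la>1$ and $\nu_j\equiv0$.

{\rm (a)} If $\la|\alpha|>|\beta|$, then every non-zero datum in $H^1$ leads to blowup, no later than at time $C(\la,\alpha,\beta)E_0(0)^{-1/2}$.

{\rm (b)} If $\la|\alpha|<|\beta|$, then there are non-zero stationary solutions in $H^1$.

{\rm (c)} If $\la|\alpha|\le|\beta|$ and $\alpha\beta<0$, then every solution with datum in $H^1$ is global.
\end{theorem}

For $\alpha\beta<0$ this is a complete dichotomy. For $0<\alpha/\beta\le1/\la$ the picture is not complete. Theorem \ref{thm3} shows that stable blowup can coexist there with stationary solutions, but we do not know whether all solutions are global when $\alpha/\beta$ is small enough, or whether all non-zero solutions blow up when $\alpha/\beta=1/\la$. We also do not know whether Theorem \ref{thm2} extends to moderate $\la$, such as $2^{5/2}$.

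Let us describe the idea behind Theorems \ref{thm1} and \ref{thm2}. Take $\beta=1$ and $\alpha=e^{-\theta\la}$. While energy passes from mode $n$ to mode $n+1$, the pair $(u_n,u_{n+1})$ moves along a circle $R(\cos\ph,\sin\ph)$, and $u_{n+2}$ is roughly $Re^{\la(\ph-\theta)}$. So mode $n+2$ is negligible until $\ph$ is close to $\theta$. It then drains mode $n+1$ on a much shorter time scale, and $u_n$ freezes near $R\cos\theta$. This remainder is a signed quantity, and it changes sign as $\theta$ passes $\pi/2$. We prove that the map from one transfer to the next is a contraction, and then choose $\theta$ so that the remainder at its fixed point is exactly zero. The description of blowup in shell models as a traveling wave, or as a fixed point of a renormalization map, comes from the physics literature \cite{DG,Ma}. Blowup in the inviscid GOY and Sabra models was recently proved for specific parameters in \cite{K}.

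Section \ref{prelim} contains the local theory. Section \ref{inviscid} proves Theorem \ref{thm5} and is independent of the later sections. We construct the wave in Section \ref{wave}, prove the viscous blowup results in Section \ref{viscous}, and derive Theorem \ref{thm4} in Section \ref{averaged}. The Appendix contains a short proof of Theorem \ref{thm1}(b).

\section{Preliminaries}\label{prelim}

To treat \eqref{model} and \eqref{ANS} together, we let each mode take values in a real Hilbert space $\mathcal H_j$. Fix unit vectors $\psi_j\in\mathcal H_j$ and bounded self-adjoint operators $L_j\ge0$ on $\mathcal H_j$, and consider
\begin{equation}\label{gen}
U_j'=-L_jU_j+N_j(u)\psi_j,\qquad u_j=\langle U_j,\psi_j\rangle,\qquad j\ge0 .
\end{equation}
The model \eqref{model} is the case $\mathcal H_j=\R$, $\psi_j=1$, $L_j=\nu_j$. We define $\|U\|_{H^s}$ and $E_j$ as before, with $|U_j|$ in place of $|u_j|$.

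\begin{proposition}\label{local}
Let $U(0)\in H^s$, $s\ge1$. Then \eqref{gen} has a unique maximal solution $U\in C([0,T),H^s)$. If $T<\infty$, then $\sup_{t<T}\sup_j\la^j|u_j(t)|=\infty$. In particular, $T$ does not depend on $s$. Moreover,
\begin{equation}\label{h}
|U_j(t)|\le h_j(t)\equiv|U_j(0)|+\int_0^t|N_j(u(r))|\,dr .
\end{equation}
\end{proposition}

\begin{proof}
We have $\|N(u)\|_{H^s}\le C\|u\|_{H^s}\sup_j\la^j|u_j|$, so $N$ is a bounded quadratic map on $H^s$. The operators $e^{-tL_j}$ define a strongly continuous contraction semigroup on $H^s$. Picard iteration in Duhamel's formula gives local existence and uniqueness, and Gronwall's inequality gives the continuation criterion. The $j$-th component of Duhamel's formula gives \eqref{h}.
\end{proof}

The nonlinearity can be written as
\[
N_j(u)=\la^ju_{j-1}(\alpha u_{j-1}+\beta u_j)-\la^{j+1}u_{j+1}(\alpha u_j+\beta u_{j+1}).
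\]
Hence, whenever the sums converge absolutely,
\begin{equation}\label{dual}
\sum_{j\ge0}N_j(u)w_j=\sum_{j\ge0}\la^{j+1}(\alpha u_j+\beta u_{j+1})(u_jw_{j+1}-u_{j+1}w_j).
\end{equation}
Also $2u_jN_j(u)=\Pi_j-\Pi_{j+1}$, where
\[
\Pi_j\equiv2\la^ju_{j-1}u_j(\alpha u_{j-1}+\beta u_j)
\]
is the energy flux. For an $H^1$ solution, $\Pi_j\to0$ locally uniformly in time. Summation therefore gives
\begin{equation}\label{energy}
E_j(t)+2\int_0^t\sum_{l\ge j}\langle L_lU_l,U_l\rangle\,dr=E_j(0)+\int_0^t\Pi_j\,dr .
\end{equation}
Since $\Pi_0=0$, the total energy $E_0$ is non-increasing, and it is constant in the inviscid case. Each $U_j'$ is then bounded. Thus, if $T<\infty$, each $U_j(t)$ and each $E_j(t)$ has a limit as $t\to T$.

\section{Blowup and regularity in the inviscid model}\label{inviscid}

Here we prove Theorem \ref{thm5}. Part (b) is immediate, because $u_j=(-\alpha/\beta)^j$ is stationary. For (a) we use a linear functional, a device that has been applied to models of KP type (see, e.g., \cite{Mi}).

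\begin{proof}[Proof of Theorem \ref{thm5}(a)]
Replacing $u$ by $-u$ if necessary, assume $\alpha>0$. Choose $c\in(1,\la)$ so that $\mu\equiv\sqrt{\la c}$ satisfies $\alpha\mu>|\beta|$. Put
\[
I=\sum_{j\ge0}c^ju_j,\qquad P_0^2=\sum_{j\ge0}\mu^{2j}u_j^2,\qquad P_1^2=\sum_{j\ge0}\mu^{2j}u_{j+1}^2\le\mu^{-2}P_0^2 .
\]
These sums converge for $u\in H^1$. By \eqref{dual},
\[
I'=\la\sum_{j\ge0}\mu^{2j}(\alpha u_j+\beta u_{j+1})(cu_j-u_{j+1})
=\la\big(\alpha cP_0^2-\beta P_1^2+(\beta c-\alpha)X\big),
\]
where $X=\sum\mu^{2j}u_ju_{j+1}\in[-P_0P_1,P_0P_1]$. The last expression is affine in $X$, so
\[
I'\ge\la\min_\pm(\alpha P_0\pm\beta P_1)(cP_0\mp P_1)\ge\la\Big(\alpha-\frac{|\beta|}\mu\Big)\Big(c-\frac1\mu\Big)P_0^2 .
\]
Now $P_0^2\ge E_0$, and $I^2\le(1-c/\la)^{-1}P_0^2$ by the Cauchy-Schwarz inequality. Hence $I'\ge c_1(E_0+I^2)$ with $c_1=c_1(\la,\alpha,\beta)>0$. So $\arctan(I/\sqrt{E_0})$ grows at rate at least $c_1\sqrt{E_0}$, and the lifespan is at most $\pi/(c_1\sqrt{E_0})$.
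\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}(c)]
After multiplying $u$ by a constant, we may assume $\beta=-1$ and $\alpha=r$, where $\rho\equiv\la r\in(0,1]$. Suppose that the lifespan $T$ is finite. Constants in this proof may depend on $T$ and on the datum. The functions $\omega_j=\la^ju_j$ satisfy
\begin{equation}\label{omega}
\omega_j'=\la\omega_{j-1}(\rho\omega_{j-1}-\omega_j)+\la^{-1}\omega_{j+1}(\omega_{j+1}-\rho\omega_j)\ge-C\omega_j^2 ,
\end{equation}
where we completed the squares. Since $\omega_j(0)\to0$, we get $\omega_j\ge-2|\omega_j(0)|$ on $[0,T)$ for all large $j$. The other modes are bounded by the energy. Thus, with $a^\pm=\max(\pm a,0)$, the numbers
\[
k_n\equiv\sup_{j\ge n}\,\sup_{t<T}\,\omega_j^-(t)
\]
are finite and tend to zero. By Proposition \ref{local}, a uniform upper bound on the $\omega_j$ will give a contradiction.

First let $\rho=1$, and put $M(t)=\max(1,\sup_j\omega_j(t))$. Locally in time this is a maximum of finitely many $C^1$ functions. If $\omega_j(t)=M(t)$, then $\omega_{j\pm1}(t)\in[-k_0,M(t)]$, and \eqref{omega} gives $\omega_j'\le(\la+\la^{-1})k_0(k_0+M)$. Hence $M'\le CM$ almost everywhere, and $M$ is bounded.

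Now let $\rho<1$, and put $m_n=\sup_{t<T}u_n^+(t)$. Fix $n\ge1$, let $b_j=r^{j-n+1}m_{n-1}$, and define
\[
\Psi(t)=\sum_{j\ge n}\big((u_j^+)^2-b_j^2\big)^+ .
\]
Let $\chi_j=1$ if $u_j>b_j$ and $\chi_j=0$ otherwise. Then $\chi_{n-1}=0$, and for almost every $t$,
\[
\Psi'=\sum_{j\ge n}(\chi_j-\chi_{j-1})\Pi_j,\qquad\Pi_j=2\la^ju_{j-1}u_j(ru_{j-1}-u_j).
\]
If $u_{j-1},u_j\ge0$, the $j$-th term is non-positive because $b_j=rb_{j-1}$. Otherwise we have $|\Pi_j|\le Ck_{n-1}(u_{j-1}^2+u_j^2)$. Therefore
\[
\Psi'\le Ck_{n-1}E_{n-1}\le Ck_{n-1}\big(\Psi+m_{n-1}^2+\la^{-2n}\big).
\]
Since $\Psi(0)\le C\la^{-2n}$, Gronwall's inequality yields
\[
m_n^2\le b_n^2+\sup_{t<T}\Psi(t)\le(r^2+Ck_{n-1})m_{n-1}^2+C\la^{-2n},
\]
with $C$ independent of $n$. As $\la r<1$ and $k_n\to0$, the sequence $\la^nm_n$ is bounded.
\end{proof}

\section{Complete energy transfer}\label{wave}

In this section and the next, $\la$ is large and
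\[
\beta=1,\qquad\alpha=\eps=e^{-\theta\la},\qquad\theta\in\Big[\frac\pi3,\frac{2\pi}3\Big],\qquad\eta=\la^{-6},\qquad\ell=\frac{\log\la}\la .
\]
The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. Note that $\eps$ is smaller than any fixed power of $1/\la$ once $\la$ is large.

If $u$ solves the inviscid model on $\Z$ and $u_{n+k}(t)=Ax_k(\la^{n+1}A(t-t_n))$, then
\begin{equation}\label{F}
x_k'=F_k(x)\equiv\la^{k-1}x_{k-1}(x_k+\eps x_{k-1})-\la^kx_{k+1}(x_{k+1}+\eps x_k),\qquad k\in\Z .
\end{equation}
We measure sizes with weights $a_k$ and distances with weights $w_k$, where
\[
a_k=w_k=2^{|k|}\quad(k\le1),\qquad\quad a_k=\eps\la^{-3k},\quad w_k=\eps\la^{-k}\quad(k\ge2).
\]
Let $\|x\|=\sup_k|x_k|/w_k$. The quadratic map $F$ is bounded both in this norm and in the norm $\sup_k|x_k|/a_k$, with bounds depending on $\la$. So \eqref{F} is an ODE in either Banach space.

We record two direct consequences of \eqref{F}. If $|x_k|\le2a_k$ for all $k\le0$, then
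\begin{equation}\label{low}
|F_k(x)|\le C(4/\la)^{|k|}\le Ca_k/\la\qquad(k\le-1).
\end{equation}
If $|x_2|\le4\eta$ and $|x_k|\le2a_k$ for all $k\ge3$, then
\begin{equation}\label{high}
|F_k(x)|\le Ca_k/\la\qquad(k\ge3).
\end{equation}
Indeed, $|F_3|\le C\eps\la^2\eta^2=Ca_3/\la$, and $|F_k|\le C\la^ka_{k-1}^2\le C\eps a_k$ for $k\ge4$.

The states at which a transfer from mode $0$ to mode $1$ begins form the set
\[
\Sigma=\{x:\ x_0=1,\ x_1=\eta,\ |x_k|\le a_k\text{ for all }k\},
\]
which is complete in the metric given by $\|\cdot\|$. The next proposition is the key step.

\begin{proposition}\label{step}
There is $\la_0$ such that the following holds for $\la\ge\la_0$. For every $x\in\Sigma$, the solution $x(t)$ of \eqref{F} with datum $x$ reaches a first time $\tau=\tau(x)\le C\log\la$ at which $x_2=\eta x_1$. Moreover:

{\rm (i)} On $[0,\tau]$ we have $|x_2|\le2\eta$ and $|x_k|\le2a_k$ for $k\ne2$. Also, $(x_2-\eta x_1)'(\tau)\ge\eta$.

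{\rm (ii)} $x_0(\tau)=\cos\theta+O(\ell)$, and $A(x)\equiv x_1(\tau)=\sin\theta+O(\ell)\in[\frac45,2]$.

{\rm (iii)} The formula $(Sx)_k=x_{k+1}(\tau)/A(x)$ defines a map $S:\Sigma\to\Sigma$, with $|(Sx)_k|\le\frac23a_k$ for $k\ne0$. For all $x,\bar x\in\Sigma$,
\[
\|Sx-S\bar x\|\le\tfrac23\|x-\bar x\|,\qquad|A(x)-A(\bar x)|\le\|x-\bar x\| .
\]
\end{proposition}

\begin{proof}
The mode $x_2$ grows by a factor exponential in $\la$, so a direct stability estimate is of no use. We pass to coordinates in which all variables but one are slow.

\smallskip
\noindent{\it Step 1. Coordinates.} Write
\[
x_0'=-x_1^2+f_0,\qquad x_1'=x_0x_1+f_1,\qquad x_2'=\la x_1(x_2+\eps x_1)+f_2,
\]
where
\begin{gather*}
f_0=\la^{-1}x_{-1}(x_0+\eps x_{-1})-\eps x_0x_1,\qquad f_1=\eps x_0^2-\la x_2(x_2+\eps x_1),\\
f_2=-\la^2x_3(x_3+\eps x_2).
\end{gather*}
Let $\kappa=\eps\la/(1+\la^2)$ and $W=x_2+\kappa(x_0+\la x_1)$. Since $\eps\la-\kappa=\kappa\la^2$, we have
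\begin{equation}\label{W}
W'=\la x_1W+\kappa g,\qquad g\equiv f_0+\la f_1+f_2/\kappa .
\end{equation}
While $x_1>0$ and $W>0$, define $R>0$, $\ph\in(0,\pi)$, $p$ and $\sigma$ by
\[
x_0=R\cos\ph,\qquad x_1=R\sin\ph,\qquad W=e^{\la(\ph-p)},\qquad\sigma=\log\tan(\ph/2).
\]
Then $\ph'=x_1+(f_1\cos\ph-f_0\sin\ph)/R$ and $\sigma'=\ph'/\sin\ph$, so that
\begin{equation}\label{slow}
\begin{gathered}
R'=f_0\cos\ph+f_1\sin\ph,\qquad p'=\frac{f_1\cos\ph-f_0\sin\ph}R-\frac\kappa{\la W}\,g,\\
\sigma'=R+\frac{f_1\cot\ph-f_0}R .
\end{gathered}
\end{equation}
The state $x$ is determined by $\ph$ and
\[
y=\big(R,\ p,\ (x_k)_{k\ne0,1,2}\big),\qquad\|y\|\equiv\max\Big\{|R|,\ |p|,\ \sup_{k\ne0,1,2}|x_k|/w_k\Big\}.
\]

\smallskip
\noindent{\it Step 2. Bounds on the vector field.} Let $\Omega$ be the region
\[
\arctan\eta\le\ph\le\tfrac{3\pi}4,\qquad\tfrac12\le R\le2,\qquad\tfrac\kappa2\le W\le3\eta,\qquad|x_k|\le2a_k\quad(k\ne0,1,2).
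\]
For fixed $\ph$ it is a product of intervals in the coordinates of $y$. Say that a function has \emph{order $\mu$} if on $\Omega$ it is bounded by $C\mu$ and, for each fixed $\ph$, is $C\mu$-Lipschitz in $y$. Orders multiply under products.

The functions $x_{-1},x_0,x_1,1/R$ have order $1$. So does $\kappa/(\la W)$, because $\partial_pW=-\la W$ and $W\ge\kappa/2$. Next, $|x_2|\le4\eta$ on $\Omega$, and $x_2$ is $C\la\eta$-Lipschitz in $y$. It follows that $f_0$, $f_1$, $f_2$ have orders $1/\la$, $\la^2\eta^2$, $\eps^2$ respectively. Since $|\cot\ph|\le1/\eta$, both $g$ and $f_1\cot\ph$ have order $1/\la$. By \eqref{slow}, each of $R'$, $p'$ and $\sigma'-R$ has order $1/\la$.

The same is true of $F_k/w_k$, uniformly in $k\ne0,1,2$. The size bounds are \eqref{low} and \eqref{high}. The Lipschitz constant of $F_k$ is at most
\[
C(4/\la)^{|k|}\ \ (k\le-1),\qquad C(\eps\la^3\eta^2+\la^2\eta w_3)\ \ (k=3),\qquad C\la^ka_{k-1}w_{k-1}\ \ (k\ge4),
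\]
and each of these is at most $Cw_k/\la$.

In particular $\sigma'\ge1/4$ on $\Omega$. Taking $\sigma$ as the independent variable, we obtain on $\Omega$
\begin{equation}\label{G}
\frac{dy}{d\sigma}=G(\sigma,y),\qquad\|G\|\le\frac C\la,\qquad\|G(\sigma,y)-G(\sigma,\bar y)\|\le\frac C\la\|y-\bar y\| .
\end{equation}
The range of $\sigma$ in $\Omega$ has length at most $C\log\la$.

\smallskip
\noindent{\it Step 3. One transfer.} Initially $\ph=\arctan\eta$, $R=1+O(\eta^2)$ and $W=\kappa(1+O(\la^{-5}))$. Hence $p=\theta+O(\ell)$, and also $x_2<\eta x_1$. Consider the solution as long as it stays in $\Omega$ and $x_2\le\eta x_1$. By Step 2, $\ph$ increases and this lasts for a time at most $C\log\la$. By Step 2, \eqref{low} and \eqref{high}, during this time
\begin{equation}\label{drift}
R=1+O(\ell),\qquad p=\theta+O(\ell),\qquad|x_k|\le(1+C\ell)a_k\quad(k\ne0,1,2).
\end{equation}
From \eqref{W} we get $W'\ge-C\kappa/\la$, so $W\ge(1-C\ell)\kappa$. From $x_2\le\eta x_1$ we get $W\le2\eta$. In particular $W<1$, so $\ph<p<3\pi/4$. Thus the solution can neither leave $\Omega$ nor cease to exist before $x_2=\eta x_1$. This proves that $\tau$ exists, and gives the bounds in (i).

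At time $\tau$ we have $W=R\big((\eta+\kappa\la)\sin\ph+\kappa\cos\ph\big)$, that is,
\begin{equation}\label{exit}
\Phi(\ph)\equiv\ph-\frac1\la\log\big((\eta+\kappa\la)\sin\ph+\kappa\cos\ph\big)=p+\frac{\log R}\la .
\end{equation}
The argument of the first logarithm lies in $[\eta^2/2,1]$. Hence $\ph(\tau)=\theta+O(\ell)$, which proves (ii). Moreover, $(x_2-\eta x_1)'(\tau)=\la\eta A(x)^2+O(\eta)\ge\eta$.

We have $(Sx)_{-1}=\cot\ph(\tau)$, $(Sx)_0=1$ and $(Sx)_1=\eta$. For all other $k$,
\begin{equation}\label{shift}
a_{k+1}\le a_k/2,\qquad w_{k+1}\le w_k/2 .
\end{equation}
Since $A(x)\ge\frac{\sqrt3}2-C\ell$ and $1/\sqrt3<2/3$, \eqref{drift} gives $|(Sx)_k|\le\frac23a_k$ for $k\ne0$.

\smallskip
\noindent{\it Step 4. Contraction.} Let $x,\bar x\in\Sigma$ and $d=\|x-\bar x\|$. The corresponding solutions $y,\bar y$ of \eqref{G} start at the same value $\sigma_0$. Their initial values of $R$ agree, and those of $p$ differ by at most $2w_2d/(\la\kappa)\le C\la^{-2}d$. Let $\sigma_1,\bar\sigma_1$ be the final values of $\sigma$, say with $\sigma_1\le\bar\sigma_1$, and let $\ph_1,\bar\ph_1\in[\pi/4,3\pi/4]$ be the final angles. By \eqref{G} and Gronwall's inequality, $y-\bar y$ changes by at most $C\ell d$ on $[\sigma_0,\sigma_1]$. On $[\sigma_1,\bar\sigma_1]$, $\bar y$ changes by at most $C|\ph_1-\bar\ph_1|/\la$. Hence
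\begin{equation}\label{diff}
\big\|\big(y(\sigma_1)-\bar y(\bar\sigma_1)\big)-\big(y(\sigma_0)-\bar y(\sigma_0)\big)\big\|\le C\ell d+\frac C\la|\ph_1-\bar\ph_1| .
\end{equation}
We have $\Phi'\ge1/2$ on $[\pi/4,3\pi/4]$. Subtracting the two equations \eqref{exit} and using the $R$ and $p$ components of \eqref{diff}, we find
\[
|\ph_1-\bar\ph_1|\le C\ell d+\frac C\la|\ph_1-\bar\ph_1| .
\]
So $|\ph_1-\bar\ph_1|\le C\ell d$, and the right side of \eqref{diff} is at most $C\ell d$. It follows that $|A(x)-A(\bar x)|$ and $|(Sx-S\bar x)_{-1}|$ are at most $C\ell d$. For $|k|\ge2$, \eqref{diff} and \eqref{shift} give
\[
|(Sx-S\bar x)_k|\le\frac{(1+C\ell)w_{k+1}d}{A(x)}+C\ell a_{k+1}d\le\Big(\frac1{\sqrt3}+C\ell\Big)w_kd .
\]
This proves (iii).
\end{proof}

For each $\theta$, the map $S$ has a unique fixed point $x^*=x^*(\theta)\in\Sigma$. We now choose $\theta$, increasing $\la_0$ if necessary.

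\begin{proposition}\label{tune}
There is $\theta_*=\pi/2+O(\ell)$ for which $x^*\in\ell^2(\Z)$ and $A(x^*)=1$.
\end{proposition}

\begin{proof}
We first check continuity in $\theta$. The norms for different $\theta$ are uniformly equivalent when $\la$ is fixed. Solutions of \eqref{F} depend continuously on $\theta$ and on the datum. The function $x_2-\eta x_1$ is negative on $[0,\tau)$ and crosses zero transversally at $\tau$. Hence $\tau$, $A$ and $S$ are continuous in $(\theta,x)$. By the factor $\frac23$ in the bound on $(Sx)_k$, the point $x^*(\theta_0)$ belongs to $\Sigma=\Sigma_\theta$ for all $\theta$ near $\theta_0$. The contraction property then gives
\[
\|x^*(\theta)-x^*(\theta_0)\|\le3\|S_\theta x^*(\theta_0)-x^*(\theta_0)\|\to0\qquad\text{as }\theta\to\theta_0 .
\]
So $x^*$ and $A=A(x^*)$ are continuous in $\theta$.

Let $x(t)$ be the solution with datum $x^*$. Then $x_k(\tau)=Ax^*_{k-1}$ for all $k$. By \eqref{low},
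\begin{equation}\label{frozen}
|x_{-n}(t)-x^*_{-n}|\le C(4/\la)^n\log\la\qquad(n\ge1,\ 0\le t\le\tau).
\end{equation}
Taking $t=\tau$ and using $A\le2$, we get
\begin{equation}\label{cauchy}
|A^{n+1}x^*_{-n-1}-A^nx^*_{-n}|\le C(8/\la)^n\log\la\qquad(n\ge1).
\end{equation}
Therefore
\[
z(\theta)\equiv\lim_{n\to\infty}A^nx^*_{-n}
\]
exists and is continuous in $\theta$. It is the value left in mode $0$ after infinitely many transfers. By \eqref{cauchy} and Proposition \ref{step}(ii),
\[
z(\theta)=Ax^*_{-1}+O(\ell)=x_0(\tau)+O(\ell)=\cos\theta+O(\ell).
\]
Hence $z(\theta_*)=0$ for some $\theta_*=\pi/2+O(\ell)$.

For this $\theta_*$, summing \eqref{cauchy} from $n$ to infinity and using $A\ge4/5$ gives
\begin{equation}\label{decay}
|x^*_{-n}|\le C(10/\la)^n\log\la .
\end{equation}
So $x^*\in\ell^2(\Z)$. The flux $2\la^{k-1}x_{k-1}x_k(x_k+\eps x_{k-1})$ tends to zero as $k\to\pm\infty$, uniformly on $[0,\tau]$. Thus the energy is conserved, and
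\[
\|x^*\|_{\ell^2}^2=\|x(\tau)\|_{\ell^2}^2=A^2\|x^*\|_{\ell^2}^2 .
\]
Since $x_0^*=1$, we conclude that $A=1$.
\end{proof}

We set $\eps_*=e^{-\theta_*\la}$.

\begin{proof}[Proof of the first claim of Theorem \ref{thm2}]
Let $\theta=\theta_*$ and let $x(t)$ be as above, so that $x_{k+1}(\tau)=x_k(0)$. By the scaling symmetry of \eqref{F}, the rule $x_{k+1}(\tau+t/\la)=x_k(t)$ extends $x$ to a solution on $[0,T_*)$, where $T_*=\la\tau/(\la-1)$. This rule says that $x_k(T_*(1-r))$, for $0<r\le1$, depends only on $\la^kr$. We may therefore define $Q$ by
\begin{equation}\label{Q}
Q(-\la^kr)=\la^{-1}T_*\,x_k(T_*(1-r)).
\end{equation}
Then $u_j(t)=Q(\la^jt)$ solves $u_j'=N_j(u)$ and has constant finite non-zero energy on $[-1,0)$. By scaling, the same holds for all $t<0$. Finally, \eqref{frozen} and \eqref{decay} show that $Q(0-)=0$.
\end{proof}

\section{Blowup in the viscous model}\label{viscous}

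Fix $\la\ge\la_0$ and $\theta\in[\pi/3,2\pi/3]$. The letter $K$ denotes constants that depend only on $\la$ and $\theta$. We work with \eqref{gen} and assume only that $0\le L_j\le\nu_j$. Let $U$ be a maximal $H^3$ solution with $E_0(0)\le M^2$, where $M\ge1$.

Extend $u_j$ by zero to $j<0$, and define $N_j$ by \eqref{N} for all $j\in\Z$. Then
\begin{equation}\label{error}
|u_j'-N_j(u)|\le\nu_j\min\{M,h_j(t)\}\qquad(j\ge0)
\end{equation}
by \eqref{h}. The left side equals $u_0^2\le M^2$ for $j=-1$ and vanishes for $j\le-2$. Accordingly, we put $\nu_{-1}=M$ and
\[
\Delta_n=\sup_{j\ge-1}\la^{-|j-n|}\la^{-j}\nu_j .
\]
The next lemma says that dissipation perturbs the $n$-th transfer by an amount linear in $\Delta_n$.

\begin{lemma}\label{pert}
There are $d_0>0$ and $K$, depending only on $\la$ and $\theta$, with the following property. Let $n\ge0$, $x\in\Sigma$, $A_n\in(0,M]$ and $d\le d_0$. Suppose that at some time $t_n$,
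\begin{equation}\label{hyp}
\big\|A_n^{-1}(u_{n+k}(t_n))_{k\in\Z}-x\big\|\le d,\qquad\frac{M\Delta_n}{A_n^2}\le d,\qquad h_{n+k}(t_n)\le A_na_k\quad(k\ge3).
\end{equation}
Then the solution exists up to a time $t_{n+1}\in(t_n,t_n+K\la^{-n}A_n^{-1})$ for which
\[
A_{n+1}\equiv u_{n+1}(t_{n+1}),\qquad x^{n+1}\equiv A_{n+1}^{-1}(u_{n+1+k}(t_{n+1}))_{k\in\Z}
\]
satisfy $\frac34A_n\le A_{n+1}\le M$, $x^{n+1}\in\Sigma$, $h_{n+1+k}(t_{n+1})\le A_{n+1}a_k$ for $k\ge3$, and
\begin{equation}\label{close}
\|x^{n+1}-Sx\|+\Big|\frac{A_{n+1}}{A_n}-A(x)\Big|\le Kd .
\end{equation}
\end{lemma}

\begin{proof}
Let $t=t_n+s/(\la^{n+1}A_n)$, $v_k(s)=u_{n+k}(t)/A_n$, and $H_k(s)=h_{n+k}(t)/A_n$ for $k\ge3$. Then $|v_k|\le H_k$ and $H_k'=|F_k(v)|$. We have $\la^{-n}\nu_{n+k}\le\la^{k+|k|}\Delta_n$. So \eqref{error} and \eqref{hyp} show that $v'=F(v)+e$, where
\[
|e_k|\le\la^4d\quad(k\le2),\qquad|e_k|\le\la^{2k}H_kd\quad(k\ge3).
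\]
Since $\la^{2k}a_k=w_k$ for $k\ge3$, we have $\|e\|\le Kd$ as long as $H_k\le2a_k$ for all $k\ge3$.

Let $x(s)$ be the solution of \eqref{F} with datum $x$, and let $\tau=\tau(x)$. By Proposition \ref{step}, $\|x(s)\|\le K$ on $[0,\tau]$. The map $F$ is bounded and Lipschitz on bounded sets. Hence there is $c\in(0,1)$, depending only on $\la$ and $\theta$, such that $\tau>c$ and $x(s)$ extends to $[0,\tau+c]$ with $\|x(s)\|\le K$, $|x_2|\le3\eta$, and
\begin{equation}\label{trans}
(x_2-\eta x_1)'\ge\eta/2\qquad\text{on }[\tau-c,\tau+c].
\end{equation}

Consider the largest initial subinterval of $[0,\tau+c]$ on which $v$ exists and
\begin{equation}\label{boot}
\|v-x\|\le1,\qquad\sup_{k\ge3}H_k/a_k\le2 .
\end{equation}
Both quantities are continuous in $s$, because $U$ is continuous in $H^3$. On this interval Gronwall's inequality gives $\|v-x\|\le Kd$. Also $|v_2|\le3\eta+w_2\le4\eta$, so \eqref{high} applies to $v$ and gives $H_k\le(1+C\ell)a_k$. For small $d_0$, both bounds improve \eqref{boot}. Moreover, \eqref{boot} bounds $\sup_j\la^j|u_j|$, so by Proposition \ref{local} the solution does not blow up. The interval is therefore all of $[0,\tau+c]$.

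By \eqref{trans}, $v_2-\eta v_1$ vanishes at some $\tilde\tau$ with $|\tilde\tau-\tau|\le Kd<c$. Then $\|v(\tilde\tau)-x(\tau)\|\le Kd$. Let $t_{n+1}$ correspond to $s=\tilde\tau$. We have $A_{n+1}/A_n=v_1(\tilde\tau)\ge\frac45-Kd\ge\frac34$, and $A_{n+1}\le M$ by the energy bound. The index shift is bounded in $\|\cdot\|$, so \eqref{close} follows.

By construction, $x_0^{n+1}=1$ and $x_1^{n+1}=\eta$. For $k\le-1$, \eqref{close} gives $|x^{n+1}_k|\le(\frac23+Kd)a_k\le a_k$. For $k\ge2$,
\[
|x_k^{n+1}|\le\frac{h_{n+1+k}(t_{n+1})}{A_{n+1}}=\frac{H_{k+1}(\tilde\tau)}{v_1(\tilde\tau)}\le3a_{k+1}\le a_k .
\]
This proves the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(a) and of the second claim of Theorem \ref{thm2}]
We give the proof for \eqref{gen} with $0\le L_j\le\nu_j$. Take $\theta=\theta_*$. Let $\zeta\in(0,d_0)$ be small and let $M=(1+\zeta)\|x^*\|_{\ell^2}$. Condition \eqref{sum} implies $\sum_n\Delta_n<\infty$, so for large $n_0$ we have
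\[
4M\sum_{n\ge n_0}\Delta_n\le\zeta .
\]
Consider the data in $H^3$ that satisfy
\begin{equation}\label{data}
E_0(0)<M^2,\qquad\big\|(u_{n_0+k}(0))_{k\in\Z}-x^*\big\|<\zeta,\qquad\sup_{k\ge3}|U_{n_0+k}(0)|/a_k<1 .
\end{equation}
This set is open. If $n_0$ is large, it contains the datum with $U_j(0)=x^*_{j-n_0}\psi_j$ for $0\le j\le2n_0$ and $U_j(0)=0$ for $j>2n_0$. This follows from $x^*\in\ell^2(\Z)$ and $|x_k^*|\le\frac23a_k$ for $k\ne0$.

Apply Lemma \ref{pert} with $n=n_0$, $t_{n_0}=0$, $A_{n_0}=1$, $x=x^{n_0}\equiv x^*$ and $d=d_{n_0}\equiv\zeta$. Then apply it for $n>n_0$ with $x=x^n$ and $d=d_n\equiv4M\Delta_n$. This is possible as long as $A_n\ge1/2$. Since $Sx^*=x^*$ and $A(x^*)=1$, Proposition \ref{step}(iii) and \eqref{close} give
\[
\|x^{n+1}-x^*\|\le\tfrac23\|x^n-x^*\|+Kd_n,\qquad\Big|\frac{A_{n+1}}{A_n}-1\Big|\le\|x^n-x^*\|+Kd_n .
\]
As $\sum d_n\le2\zeta$, summation over the completed steps yields
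\[
\sum_n\|x^n-x^*\|\le6K\zeta,\qquad\sum_n\Big|\frac{A_{n+1}}{A_n}-1\Big|\le8K\zeta .
\]
For small $\zeta$ we thus have $A_n\ge1-8K\zeta>1/2$ at every step, and the iteration never stops. Moreover, $x^n\to x^*$, $A_n\to A_\infty\ge1-8K\zeta$, and $t_n$ increases to a finite limit $T$. Since $\la^nu_n(t_n)\to\infty$, the lifespan is exactly $T$.

For each $k$ we have $u_{n+k}(t_n)\to A_\infty x_k^*$. In view of \eqref{Q}, this is the convergence claimed in Theorem \ref{thm2}. Finally, for any fixed $j$, Fatou's lemma gives
\[
\lim_{t\to T}E_j(t)=\lim_{n\to\infty}E_j(t_n)\ge A_\infty^2\|x^*\|_{\ell^2}^2\ge\Big(\frac{1-8K\zeta}{1+\zeta}\Big)^2E_0(0).
\]
This is \eqref{loss} when $\zeta$ is small. The $H^s$ norms with $s>0$ tend to infinity because $\|U\|_{H^s}^2\ge\la^{2sj}E_j$ for every $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take $M=2$ and $\zeta=d_0$. In \eqref{data}, replace $x^*$ by the element of $\Sigma$ whose only non-zero entries are $x_0=1$ and $x_1=\eta$. The resulting set is open and non-empty. The hypothesis gives $\Delta_n\le C_\nu2^{-n}$ for some constant $C_\nu$. Iterating Lemma \ref{pert} with $d=d_0$, we have $A_n\ge(3/4)^{n-n_0}$, and so
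\[
M\Delta_nA_n^{-2}\le2C_\nu2^{-n_0}(8/9)^{n-n_0}\le d_0
\]
if $n_0$ is large. Hence the iteration never stops. Since $\la^nA_n$ grows geometrically, the times $t_n$ are bounded and $\la^nu_n(t_n)\to\infty$.
\end{proof}

\section{The averaged Navier-Stokes equation}\label{averaged}

Let $B(u,v)=-\frac12P[(u\cdot\nabla)v+(v\cdot\nabla)u]$, where $P$ is the Leray projection, and let $\Dil_\mu u(x)=\mu^{3/2}u(\mu x)$. Following \cite[Section 1.1]{T2}, an \emph{averaged Euler bilinear operator} is given on divergence free fields in $H^{10}(\R^3)$ by
\[
\langle\tilde B(u,v),w\rangle=\mathbb E\,\langle B(T_1u,T_2v),T_3w\rangle,\qquad T_i=m_i(D)\operatorname{Rot}_{R_i}\Dil_{\mu_i}.
\]
Here the $R_i$ are random rotations, the $\mu_i$ are random numbers in a fixed compact subset of $(0,\infty)$, and the $m_i(D)$ are random real Fourier multipliers of order zero. It is required that $\mathbb E\prod_{i=1}^3\sup_{\xi\ne0}|\xi|^{k_i}|\nabla^{k_i}m_i(\xi)|<\infty$ for all $k_1,k_2,k_3\ge0$. A mild solution of \eqref{ANS} is a continuous divergence free $H^{10}$-valued solution of the corresponding Duhamel equation.

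These trilinear forms make up a vector space, since one can mix the probability measures and absorb constants into $m_1$. The space is preserved when any one argument is composed with a fixed dilation or a fixed real multiplier of order zero. For multipliers, this holds because rotations and dilations of a symbol do not change its seminorms. We need the following special case of a theorem of Tao.

\begin{theorem}[{\cite[Theorem 3.2]{T2}}]\label{cascade}
Let $\epsilon_0>0$ be a sufficiently small absolute constant and $b=1+\epsilon_0$. Let $\psi$ be a real divergence free Schwartz field with $\hat\psi$ supported in $\{1-2\epsilon_0\le|\xi|\le1+2\epsilon_0\}$. Then
\[
\sum_{n\in\Z}b^{5n/2}\langle u,\Dil_{b^n}\psi\rangle\langle v,\Dil_{b^n}\psi\rangle\langle w,\Dil_{b^n}\psi\rangle
\]
is the trilinear form of an averaged Euler bilinear operator.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm4}]
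Choose $\psi$ as above, with $\|\psi\|_{L^2}=1$ and $\hat\psi$ supported in $\mathcal A=\{1\le|\xi|\le b^{1/2}\}$. Let $\Lambda$ be an integer power of $b$ with $\la\equiv\Lambda^{5/2}\ge\la_0$. For $j\ge0$, put $\psi_j=\Dil_{\Lambda^j}\psi$ and $u_j=\langle u,\psi_j\rangle$.

Let $\chi_0$ be a smooth real radial function equal to $1$ on $\mathcal A$ and supported in $\{b^{-1/4}<|\xi|<b^{3/4}\}$. Then $\chi(\xi)=\sum_{j\ge0}\chi_0(\Lambda^{-j}\xi)$ is a multiplier of order zero. Replacing $u$ by $\chi(D)u$ in Theorem \ref{cascade} shows that
\[
\sum_{j\ge0}\la^ju_jv_jw_j
\]
is an averaged Euler form. Replacing $u$ by $\Dil_{1/\Lambda}u$ changes $u_j$ to $u_{j+1}$, and the same applies to $v$ and $w$. Hence
\[
\sum_{j\ge0}\la^{j+1}(\eps_*u_j+u_{j+1})(v_jw_{j+1}-v_{j+1}w_j)
\]
is also an averaged Euler form. Let $\tilde B$ be the operator given by its symmetrization in $u$ and $v$. Clearly $\langle\tilde B(u,u),u\rangle=0$. By \eqref{dual},
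\[
\tilde B(u,u)=\sum_{j\ge0}N_j(u)\psi_j,\qquad\alpha=\eps_*,\quad\beta=1 .
\]

Let $\mathcal H_j$ be the space of real divergence free $L^2$ fields with Fourier support in $\Lambda^j\mathcal A$. These spaces are mutually orthogonal and invariant under $m(|D|)$. Let $U_j$ be the projection of $u$ onto $\mathcal H_j$. Then \eqref{ANS} splits into a linear equation for $u-\sum U_j$ and the system \eqref{gen}, with $L_j$ the restriction of $m(|D|)$ to $\mathcal H_j$. The $H^{10}(\R^3)$ norm of $\sum U_j$ is equivalent to the discrete $H^4$ norm of $U$. The monotonicity assumptions give
\[
m(\Lambda^j)\le L_j\le b^{5/4}m(\Lambda^j).
\]
They also show that $\la^{-j}m(\Lambda^j)$ is non-increasing, and that its sum diverges exactly when \eqref{tao} holds.

If the sum diverges, all solutions are global by Proposition \ref{reg} below. If it converges, the proof of Theorem \ref{thm1}(a) applies with $\nu_j=b^{5/4}m(\Lambda^j)$. It gives a finite linear combination of the $\psi_j$ whose solution blows up and satisfies \eqref{loss}. This datum is a Schwartz field, and \eqref{loss} implies $\|u(t)\|_{H^s(\R^3)}\to\infty$ for all $s>0$.
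\end{proof}

\section{Appendix}

The following proposition contains Theorem \ref{thm1}(b). The condition in it, and the idea of a recursion in $j$ for the energy and dissipation of the high modes, are due to Barbato, Morandin and Romito \cite{BMR2,BMR3}, following \cite{T1}. We include a proof that covers the system \eqref{gen}.

\begin{proposition}\label{reg}
Let $\la>1$ and $\alpha,\beta\in\R$. Assume that $L_j\ge\nu_j$, that $\inf_j\nu_j>0$, and that $g_j\equiv\la^{-j}\nu_j$ is non-increasing with $\sum g_j=\infty$. Then every $H^1$ solution of \eqref{gen} is global.
\end{proposition}

\begin{proof}
Let $T$ be the lifespan, and put
\[
D_j=\sum_{l\ge j}\nu_l\int_0^T|U_l|^2\,dt,\qquad Y_j=\sup_{t<T}E_j(t)+D_j,\qquad y_j=\la^{2j}Y_j .
\]
The numbers $Y_j$ are finite by \eqref{energy}, and they are non-increasing in $j$. By Proposition \ref{local}, it suffices to show that $y_j$ is bounded. Constants below depend on $\la,\alpha,\beta$.

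We have $|\Pi_j|\le C\la^jY_{j-1}^{1/2}(|U_{j-1}|^2+|U_j|^2)$. Since $g_{j-1}\ge g_j$, \eqref{energy} gives
\begin{equation}\label{rec}
Y_j\le2E_j(0)+Cg_j^{-1}Y_{j-1}^{1/2}(D_{j-1}-D_{j+1}).
\end{equation}
Call $j\ge1$ \emph{bad} if $Y_j>\max\{\la^{-4}Y_{j-1},4E_j(0)\}$, and \emph{good} otherwise. For bad $j$, the last term of \eqref{rec} is at least $Y_j/2>\la^{-4}Y_{j-1}/2$. Using $D_{j\pm1}\le Y_{j-1}$, we obtain
\[
g_j\le CY_{j-1}^{-1/2}(D_{j-1}-D_{j+1})\le2C\big(D_{j-1}^{1/2}-D_{j+1}^{1/2}\big).
\]
This has two consequences. First, $\sum_{j\text{ bad}}g_j<\infty$. Second, since $\inf\nu_j>0$, there is $c>0$ such that $y_{j-1}\ge c$ for every bad $j$.

The datum is in $H^1$, so there is $J$ with $4\la^{2j}E_j(0)<c$ for all $j\ge J$. If $y_j<c$ for some $j\ge J$, then $j+1$ is good and so $y_{j+1}<c$. By induction, the sequence is then bounded.

Suppose instead that $y_j\ge c$ for all $j\ge J$. Then $y_j\le\la^{-2}y_{j-1}$ for good $j>J$, while $y_j\le\la^2y_{j-1}$ for all $j$. Since $y_n\ge c$, the number of bad indices in $(J,n]$ is at least $(n-J)/2-C'$, with $C'$ independent of $n$. As $g_j$ is non-increasing, summation by parts gives
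\[
\sum_{J<j\le n,\ j\text{ bad}}g_j\ge\frac12\sum_{J<j\le n}g_j-C'g_{J+1}.
\]
The right side tends to infinity with $n$, which is a contradiction.
\end{proof}

\end{document}
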